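\documentclass[a4paper,10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diverg}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Random ODEs and transport equations with non-Sobolev drift: time cancellations, uniqueness and renormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}
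\maketitle

\begin{abstract}
We study transport equations and ODEs with a random incompressible drift that need not be continuous or have any derivative in space. The time integral of the drift is assumed to be the sum of a forward and a backward $H^1$-valued martingale and of the integral of a $W^{1,1}$ field. We prove that almost every realization then has a unique regular Lagrangian flow, that all bounded weak solutions are unique and renormalized, and that there is no anomalous dissipation. For reversible Markov drifts it suffices that the Green--Kubo integral of the velocity gradient be finite, which is a condition on the covariance alone. Independence between scales, finite range of dependence and higher moments are not needed. For Gaussian drifts with Ornstein--Uhlenbeck modes we also prove uniqueness from every initial point, even when the Green--Kubo sum diverges logarithmically. This decides the critical line for the self-similar Gaussian ensembles. We end with examples, among them SDEs with L\'evy noise, and a counterexample.
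\end{abstract}

\section{Introduction}

Let $\T^d=\R^d/\Z^d$ and let $b\colon[0,T]\times\T^d\to\R^d$ be an integrable vector field, divergence-free unless we say otherwise. Three problems are attached to it:
\begin{enumerate}
\item the ordinary differential equation
\begin{equation}\tag{ODE}\label{ODE}
\dot X_t=b(t,X_t);
\end{equation}
\item the transport equation
\begin{equation}\tag{TE}\label{TE}
\partial_tu+\diverg(bu)=0,\qquad u|_{t=0}=u_0\in L^\infty;
\end{equation}
\item the limit $\kappa\to0$ in the advection--diffusion equation
\begin{equation}\tag{ADE}\label{ADE}
\partial_tu+\diverg(bu)=\kappa\Delta u,\qquad u|_{t=0}=u_0 .
\end{equation}
\end{enumerate}
We call $b$ \emph{well-posed} if \eqref{ODE} has a unique measure-preserving flow, this flow carries every bounded solution of \eqref{TE}, and the solutions of \eqref{ADE} converge strongly with no residual dissipation (Definition~\ref{def wp}). Our drift will be random, and we ask when almost every realization is well-posed.

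\subsection{Deterministic drifts}

By DiPerna and Lions~\cite{DL}, $b$ is well-posed if it belongs to $L^1_tW^{1,1}_x$. Ambrosio~\cite{Am} extended this to $L^1_tBV_x$, and Crippa and De Lellis~\cite{CDL} gave a proof for $W^{1,p}$, $p>1$, by estimating the separation of trajectories. One full derivative is needed in general. Uniqueness fails for bounded fields~\cite{De}, and for fields that are H\"older continuous with any given exponent below one~\cite{CCS}.

\subsection{Random drifts}

The counterexamples rely on a precise timing between scales. It is natural to expect that they disappear when the small scales decorrelate quickly. This has been proved in two situations.

The first is $b(t,x)=v(t,x+W_t)$, with $v$ deterministic and $W$ a noise, so that \eqref{ODE} is an SDE written in a moving frame. For Brownian $W$ see~\cite{Da,FGP}. In~\cite{BFGM} uniqueness is proved realization by realization for $v$ in the Ladyzhenskaya--Prodi--Serrin class. In~\cite{FNO} it is proved for $v\in L^2$ within a restricted class of adapted solutions. For jump noise and $v$ H\"older, or fractional Sobolev with high integrability, see~\cite{Pr,Zh,BPZZ}.

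The second situation is modelled on the Gaussian ensembles of~\cite{CGHKV}. On the torus these are the centered, homogeneous, stationary Gaussian fields with
\begin{equation}\label{ensemble}
E\big[\hat b_k(t)\otimes\overline{\hat b_k(0)}\big]=|k|^{-d-2\alpha}e^{-|k|^{2\beta}|t|}P_k,\qquad k\in2\pi\Z^d\setminus\{0\},\quad \alpha,\beta>0 .
\end{equation}
Here $P_k$ is the projection on $k^\perp$. In the compressible ensembles it is a fixed nonnegative combination of the projections on $k^\perp$ and on $k$. The closest work to ours is that of Colombo, Hess-Childs and Rowan~\cite{CHCR}. They treat H\"older fields with a multiscale decomposition of finite range in time, and obtain almost sure uniqueness above a threshold which for \eqref{ensemble} reads $\alpha+\beta>1$. They also construct ill-posed fields below the threshold. Luongo and Pappalettera~\cite{LP} prove anomalous dissipation and almost sure non-uniqueness for \eqref{ensemble} itself, in a range of parameters with $\alpha+\beta<1$.

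\subsection{Aim and assumptions}

These positive results need either the structure of an additive noise or pointwise regularity together with a special decomposition. We are after the counterpart of the DiPerna--Lions theorem: a criterion in integral norms under which decorrelation in time replaces the missing derivative. It should apply to discontinuous and intermittent fields whose scales depend on each other. To our knowledge no such criterion was available. We also treat the line $\alpha+\beta=1$, which lies between the ranges of \cite{CHCR} and~\cite{LP}.

Let $b$ be a jointly measurable random field on $(\Omega,\mathcal A,P)$, almost surely divergence-free and in $L^1([0,T]\times\T^d)$.

\begin{condition}[LZ]\label{LZ}
There are a complete increasing filtration $(\F_t)$ and a complete decreasing filtration $(\F^t)$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For $s<t$, the field $\int_s^tb_u\,du$ is $\F_t\cap\F^s$-measurable.
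\item[\rm(ii)] For $s<t$, almost surely,
\begin{equation}\label{decomp}
\int_s^t(b_u-a_u)\,du=(M_t-M_s)+(\hat M_s-\hat M_t).
\end{equation}
Here $a\in L^1(\Omega\times[0,T];W^{1,1})$, and $M$, $\hat M$ are square integrable $H^1$-valued processes with $M_0=\hat M_T=0$. The process $M$ is an $(\F_t)$-martingale. The process $\hat M$ is a backward martingale, that is, $E[\hat M_s|\F^t]=\hat M_t$ for $s\le t$.
\end{enumerate}
\end{condition}

The name refers to the forward--backward decomposition of Lyons and Zheng~\cite{LZ}. For $M=\hat M=0$ we recover the DiPerna--Lions class. In general only the time integral of $b$ has a derivative in space.

\subsection{Criticality}

The following heuristic computation locates the threshold. At distance $r$, the relative velocity in \eqref{ensemble} has size $r^\alpha$ and is renewed after a time $r^{2\beta}$. In unit time it produces a relative displacement of order $r^{\alpha+\beta}$. This is small compared with $r$ when $\alpha+\beta>1$. When $\alpha+\beta=1$, all dyadic scales contribute equally to the variance of the time-integrated velocity gradient, and this variance diverges logarithmically.

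\subsection{Well-posedness results}

Our main result is the following.

\begin{theorem}\label{main}
Under Condition~\ref{LZ}, almost every realization of $b$ is well-posed.
\end{theorem}

The exceptional event does not depend on the initial datum. Uniqueness holds among all bounded solutions, including those that depend on the future of $b$. For reversible Markov drifts the hypothesis can be checked on the covariance.

\begin{theorem}\label{GK thm}
Let $b(t,x)=v(x,\eta_t)$ be divergence-free with $E\|b(0)\|_{L^2}^2<\infty$, where $\eta$ is a stationary reversible Markov process. If
\begin{equation}\label{GK}
\sum_k|k|^2\int_0^\infty e^{-t}\,E\big[\hat b_k(t)\cdot\overline{\hat b_k(0)}\big]\,dt<\infty,
\end{equation}
then almost every realization of $b$ is well-posed.
\end{theorem}

The sum in \eqref{GK} is the Green--Kubo integral $\int_0^\infty e^{-t}E\langle\nabla b(t),\nabla b(0)\rangle_{L^2}\,dt$. Theorem~\ref{markov} is the general version, for non-reversible $\eta$ and time-dependent $v$. It uses the $H_{-1}$ norm of Kipnis and Varadhan~\cite{KV}, which is a standard tool for the long-time behaviour of a tracer~\cite{KLO}. Here the norm is applied to $\nabla b$ and governs the small scales.

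The proof of Theorem~\ref{main} has two parts. Section~\ref{sec det} gives a deterministic criterion that involves only the flows of the mollified drifts. Section~\ref{sec prob} verifies it by martingale estimates along these smooth flows. Since the rough trajectories never enter the probabilistic part, no adaptedness is required of them.

\subsection{Results for individual trajectories}

For Gaussian drifts we can treat every initial point and pass slightly beyond \eqref{GK}.

\begin{theorem}\label{critical}
Let $b$ be the ensemble \eqref{ensemble}, compressible or not, with $\alpha>0$ and $\alpha+\beta\ge1$. Almost surely, exactly one solution of \eqref{ODE} passes through each point of $[0,T]\times\T^d$, and these solutions form a flow of homeomorphisms.
\end{theorem}

The new case is $\alpha+\beta=1$; Theorem~\ref{gauss} covers general spectra. The proof adapts two techniques of Beck, Flandoli, Gubinelli and Maurelli~\cite{BFGM}. One is an energy estimate for the closed parabolic system satisfied by moments of first derivatives. The other is duality with regularized solutions (see also~\cite{Sh}). In our setting the system is parabolic only in the variables of the environment.

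\subsection{Scope of the results}

Condition~\ref{LZ} and the hypotheses of~\cite{CHCR} are not nested. We do not treat general finite range fields, or the autonomous fields that are the main subject of that paper. As in the DiPerna--Lions theory, Theorem~\ref{main} concerns families of trajectories with bounded density, not single trajectories. Section~\ref{sec ex} shows that the power $|k|^2$ in Theorem~\ref{markov} cannot be lowered. Theorem~\ref{critical} shows that \eqref{GK} is nevertheless not necessary.

\section{A deterministic criterion}\label{sec det}

In this section $b\in L^1([0,T]\times\T^d)$ is a fixed divergence-free Borel field. All randomness lives on an auxiliary space, with probability $\bP$ and expectation $\bE$. We write $|x-y|$ for the distance on $\T^d$.

\subsection{Definitions and statement}

An \emph{integral curve} is an absolutely continuous path that solves \eqref{ODE} for a.e.\ $t\in[0,T]$. A \emph{regular curve} is a random integral curve $X$ such that, for some constant $L$ and all $t$, the law of $X_t$ is at most $L\,dx$. Bounded weak solutions of \eqref{TE} and \eqref{ADE} are always taken weakly-$*$ continuous in time.

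\begin{definition}\label{def wp}
The field $b$ is \emph{well-posed} if the following hold.
\begin{enumerate}
\item[\rm(a)] There is a Borel map $\Phi$ such that $t\mapsto\Phi_t(x)$ is an integral curve starting at $x$ for a.e.\ $x$. Each $\Phi_t$ preserves Lebesgue measure and is a.e.\ invertible. Every regular curve satisfies $X=\Phi(X_0)$ a.s.
\item[\rm(b)] For every $u_0\in L^\infty$, the only bounded weak solution of \eqref{TE} is $u_t=u_0\circ\Phi_t^{-1}$. In particular it is renormalized: $F(u)$ is a solution for every continuous $F$.
\item[\rm(c)] Let $b_n\to b$ in $L^1$ be divergence-free and let $0\le\kappa_n\to0$. Let $u_n$ be uniformly bounded weak solutions of \eqref{ADE} with data $b_n,\kappa_n,u_0$, such that
\[
\|u_n(t)\|_{L^2}^2+2\kappa_n\int_0^t\|\nabla u_n\|^2_{L^2}\,ds\le\|u_0\|_{L^2}^2\qquad\text{for all }t.
\]
Then $u_n(t)\to u_t$ in $L^2$ for every $t$, and $\kappa_n\int_0^T\|\nabla u_n\|_{L^2}^2\,ds\to0$.
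\end{enumerate}
\end{definition}

Fix a smooth probability density $\rho$ supported in the unit ball $B_1$. For $j\ge5$ set $r_j=2^{-j}$, and let $f^j$ be the convolution in space of $f$ with $r_j^{-d}\rho(\cdot/r_j)$. Since $\|b^j_t\|_{C^1}\le C_j\|b_t\|_{L^1}$, the field $b^j$ has a classical measure-preserving flow $\Phi^j_{s,t}$, $s,t\in[0,T]$. We call its integral curves \emph{$j$-trajectories}.

\begin{definition}\label{def control}
Let $f\in L^1([0,T]\times\T^d;\R^d)$, let $\delta>0$, and let $g\colon[0,T]\times\T^{2d}\to[0,\infty]$ be Borel. The pair $(\delta,g)$ \emph{controls $f$ at level $j$} if
\begin{equation}\label{control}
\frac1{r_j}\Big|\int_s^t\big(f^{j+1}(u,y_u)-f^j(u,x_u)\big)\,du\Big|\le\delta+\int_s^tg(u,x_u,y_u)\,du
\end{equation}
whenever $x$ is a $j$-trajectory, $y$ is a $(j+1)$-trajectory and $|x_u-y_u|\le5r_j$ on $[s,t]$. Taking the infimum over such pairs, we set
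\[
[f]_j=\sup_{m\ge1}\;m^{-2/3}\inf_{(\delta,g)}\big(\delta m+r_j^{-d}\|g\|_{L^1}\big),\qquad
\Gamma_n(f)=\sum_{j\ge n}2^{-(j-n)/3}[f]_j .
\]
\end{definition}

The trajectories in this definition are always those of $b$, whatever $f$ is. The absolute value in \eqref{control} is outside the integral, so oscillations of amplitude below $\delta$ cost nothing.

\begin{theorem}\label{criterion}
Assume that $\Gamma_n(b)<\infty$ for all $n$ and that
\begin{equation}\label{crit}
\inf_{\ell}\ \liminf_{n\to\infty}\ \Gamma_n(b-b^\ell)\,\big(1+\Gamma_n(b)\big)^2=0 .
\end{equation}
Then $b$ is well-posed.
\end{theorem}

\subsection{Strategy of proof}

We follow a regular curve, up to an error $2r_j$, by pieces of $j$-trajectories. Let $\nu_j$ be the expected number of pieces. Integrability of $b$ gives only $\nu_j\le C2^j$. A change of piece at level $n$ requires a relative displacement $r_n$, and we expand this displacement over the finer levels. By \eqref{control}, level $j$ contributes a term that is sublinear in the number of pieces and has weight $2^{n-j}$. This improves the trivial bound to a bound by $\Gamma_n(b)$ alone. The same expansion then shows that two regular curves cannot separate.

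In the rest of the section, $C$ depends only on $d$ and on the constant $L$ of the regular curves involved.

\subsection{Preparation}

Let $X$ be a regular curve. An \emph{$n$-escort} of $X$ is a pair $(\I,V)$ with the following properties:
\begin{itemize}
\item $\I$ is a random family of disjoint subintervals of $[0,T]$, with $\bE\#\I<\infty$;
\item on each $I\in\I$, the process $V$ is an $n$-trajectory and $|V_t-X_t|\le4r_n$;
\item for every $t$,
\begin{equation}\label{density}
\bP\big(t\in\textstyle\bigcup\I,\ V_t\in dx\,\big|\,X\big)\le2|B_{r_n}|^{-1}dx .
\end{equation}
\end{itemize}
On the event $\{t\in\bigcup\I\}$, the law of $(X_t,V_t)$ is at most $Cr_n^{-d}1_{\{|x-y|\le4r_n\}}\,dx\,dy$. Hence, for $f\in L^1$,
\begin{equation}\label{trivial}
\bE\int_{\bigcup\I}|f(t,X_t)-f^n(t,V_t)|\,dt\le C\sup_{|h|\le5r_n}\|f(\cdot,\cdot+h)-f\|_{L^1}.
\end{equation}
The right-hand side is at most $C\|f\|_{L^1}$ and tends to zero as $n\to\infty$.

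We construct two escorts at each level $j$. For $s\in[0,T]$ and $w\in B_1$ let
\[
\theta(s,w)=\inf\big\{t\in[s,T]:|\Phi^j_{s,t}(X_s+r_jw)-X_t|\ge2r_j\big\},
\]
with $\inf\emptyset=\infty$. Let $\pi$ be the uniform probability on $B_1$. Define the \emph{restart times} by $s_0=0$ and, as long as $s_k<\infty$,
\[
s_{k+1}=\inf\big\{t\le T:\pi(\theta(s_k,\cdot)\le t)\ge\tfrac12\big\}.
\]
If $\theta(s,w)$ is finite, then $r_j\le\int_s^{\theta(s,w)}(|b(u,X_u)|+\|b^j_u\|_\infty)\,du$. So the gaps $s_{k+1}-s_k$ are bounded below for each path, and the number $N_j=N_j(X)\ge1$ of finite restart times is finite. All these objects are Borel functions of the path $X$. Since $s_{k+1}$ is a median,
\[
\pi\big(\theta(s_k,\cdot)\ge s_{k+1}\big)\ge\tfrac12\ \text{ if }s_k<\infty,\qquad
\pi\big(\theta(s_k,\cdot)\le s_{k+1}\big)\ge\tfrac12\ \text{ if }s_{k+1}<\infty .
\]

\emph{The shadow.} Given $X$, for each finite $s_k$ draw $w_k$ uniformly from $\{\theta(s_k,\cdot)\ge s_{k+1}\}$. Set
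\[
Z^j_t=\Phi^j_{s_k,t}(X_{s_k}+r_jw_k),\qquad t\in[s_k,s_{k+1})\cap[0,T].
\]
Then $|Z^j_t-X_t|\le2r_j$ on $[0,T]$. The bound \eqref{density} holds because $\Phi^j$ preserves measure. Thus $Z^j$ is a $j$-escort whose $N_j$ intervals cover $[0,T]$.

\emph{The escaping escort.} Given $X$, for each finite $s_{k+1}$ draw $w_k$ uniformly from $\{\theta(s_k,\cdot)\le s_{k+1}\}$. Define $V$ by the same formula on $[s_k,\theta(s_k,w_k))$. This gives $N_j-1$ intervals, and \eqref{density} holds again. Across each of them the distance $|V-X|$ grows by at least $r_j$. Therefore $\nu_j:=\bE N_j$ satisfies
\begin{equation}\label{escape}
\nu_j-1\le\frac1{r_j}\,\bE\sum_{I\in\I}\Big|\int_I\big(b(t,X_t)-b^j(t,V_t)\big)\,dt\Big| .
\end{equation}
The proof of \eqref{trivial} did not use $\bE\#\I<\infty$, so we obtain
\begin{equation}\label{apriori}
\nu_j\le1+C\|b\|_{L^1}2^j .
\end{equation}
In particular both families have a finite expected number of intervals, as required of an escort.

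\subsection{Main estimates}

\begin{lemma}\label{telescope}
Let $(\I,V)$ be an $n$-escort of a regular curve $X$, and let $\nu=\bE\#\I$. For every $f\in L^1$,
\[
\frac1{r_n}\,\bE\sum_{I\in\I}\Big|\int_I\big(f(t,X_t)-f^n(t,V_t)\big)\,dt\Big|
\le C\sum_{j\ge n}2^{n-j}[f]_j\,(\nu+\nu_j+\nu_{j+1})^{2/3}.
\]
\end{lemma}

\begin{proof}
Draw shadows $Z^j$, $j>n$, which given $X$ are independent of each other and of $(\I,V)$. In this proof put $Z^n=V$. On $\bigcup\I$, for $J>n$,
\begin{equation}\label{sum}
f(t,X_t)-f^n(t,V_t)=\sum_{j=n}^{J-1}\big(f^{j+1}(t,Z^{j+1}_t)-f^j(t,Z^j_t)\big)+\big(f(t,X_t)-f^J(t,Z^J_t)\big).
\end{equation}
By \eqref{trivial}, the contribution of the last term vanishes as $J\to\infty$.

Fix $j\ge n$. On $\bigcup\I$ we have $|Z^j_t-X_t|\le4r_j$ and $|Z^{j+1}_t-X_t|\le r_j$, hence $|Z^j_t-Z_t^{j+1}|\le5r_j$. By \eqref{density} and conditional independence, the law of $(Z^j_t,Z^{j+1}_t)$ on the event $\{t\in\bigcup\I\}$ has a density at $(x,y)$ of at most
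\[
Cr_j^{-2d}\,\bP(|X_t-y|\le r_j)\le Cr_j^{-d}.
\]
Cut the intervals of $\I$ at the restart times of levels $j$ and $j+1$. This produces at most $\#\I+N_j+N_{j+1}$ pieces. On each piece, $Z^j$ is a $j$-trajectory and $Z^{j+1}$ is a $(j+1)$-trajectory. If $(\delta,g)$ controls $f$ at level $j$, we apply \eqref{control} on every piece and find
\[
\frac1{r_j}\,\bE\sum_{I\in\I}\Big|\int_I\big(f^{j+1}(t,Z^{j+1}_t)-f^j(t,Z^j_t)\big)\,dt\Big|
\le\delta(\nu+\nu_j+\nu_{j+1})+Cr_j^{-d}\|g\|_{L^1}.
\]
The infimum of the right-hand side is at most $C[f]_j(\nu+\nu_j+\nu_{j+1})^{2/3}$. Multiply by $r_j/r_n=2^{n-j}$ and sum over $j$ in \eqref{sum}.
\end{proof}

\begin{lemma}\label{count}
For every regular curve and all $j\ge n$, we have $\nu_j\le C2^{j-n}(1+\Gamma_n(b))^3$.
\end{lemma}

\begin{proof}
Let $\Sigma=\sup_{j\ge n}2^{n-j}\nu_j$. Then $1\le\Sigma<\infty$ by \eqref{apriori}. Fix $i\ge n$ and apply Lemma~\ref{telescope}, with $f=b$, to the escaping escort of level $i$. For $j\ge i$ we have $\nu_i+\nu_j+\nu_{j+1}\le4\cdot2^{j-n}\Sigma$. So \eqref{escape} gives
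\[
2^{n-i}\nu_i\le1+C\sum_{j\ge i}2^{n-j}[b]_j\,2^{2(j-n)/3}\,\Sigma^{2/3}\le1+C\Gamma_n(b)\Sigma^{2/3}.
\]
Take the supremum over $i$ and divide by $\Sigma^{2/3}$. This yields $\Sigma^{1/3}\le1+C\Gamma_n(b)$.
\end{proof}

\begin{proposition}\label{nobranch}
Under the assumptions of Theorem~\ref{criterion}, let $X$ and $Y$ be regular curves on the same probability space. Almost surely, if $X_s=Y_s$ for some $s$, then $X=Y$.
\end{proposition}

\begin{proof}
\emph{Step 1: A crossing interval.} Put $q_t=|X_t-Y_t|$. Let $\mathcal B_n$ be the event that $\min q=0$ and $\max q\ge2r_n$. These events increase with $n$, and we must show that their union $\mathcal B$ is negligible.

On $\mathcal B_n$, let $t_1$ be the first time by which $q$ has taken both values $r_n$ and $2r_n$. Let $t_0$ be the last time before $t_1$ at which $q$ takes the one of these values that differs from $q_{t_1}$. Put $I_n=[t_0,t_1]$, and put $I_n=\emptyset$ outside $\mathcal B_n$. Then $r_n\le q\le2r_n$ on $I_n$, and
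\[
r_n1_{\mathcal B_n}\le\Big|\int_{I_n}\big(b(t,X_t)-b(t,Y_t)\big)\,dt\Big| .
\]
Fix $\ell$ and write $b=b^\ell+f$. We obtain
\begin{equation}\label{cross}
\bP(\mathcal B_n)\le2\,\bE\int_0^T1_{\{0<q_t\le2r_n\}}\|\nabla b^\ell_t\|_\infty\,dt+\frac1{r_n}\,\bE\Big|\int_{I_n}\big(f(t,X_t)-f(t,Y_t)\big)\,dt\Big| .
\end{equation}
The first term tends to zero as $n\to\infty$, by dominated convergence.

\emph{Step 2: The rough part.} Given $(X,Y)$, draw a shadow $V$ of $X$ at level $n$. Let $\I$ consist of the pieces into which its restart times cut $I_n$, so that $\#\I\le N_n(X)$. On $I_n$ we have $|V-X|\le2r_n$ and $|V-Y|\le4r_n$. The bound \eqref{density} holds conditionally on the pair $(X,Y)$. Hence $(\I,V)$ is an $n$-escort of both curves.

Add and subtract $f^n(t,V_t)$ in the last term of \eqref{cross}, and apply Lemmas~\ref{telescope} and~\ref{count} to $X$ and to $Y$. That term is then at most
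\[
C\sum_{j\ge n}2^{n-j}[f]_j\,2^{2(j-n)/3}(1+\Gamma_n(b))^2=C\,\Gamma_n(b-b^\ell)(1+\Gamma_n(b))^2 .
\]
Take the lower limit in $n$ and then the infimum over $\ell$. By \eqref{crit}, $\bP(\mathcal B)=0$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{criterion}}

What remains is a standard argument, which uses only the conclusion of Proposition~\ref{nobranch}. We need Ambrosio's superposition principle \cite[Section~3]{AC}: \emph{if $b\in L^1$ and $u\ge0$ is a bounded weak solution of \eqref{TE} with unit mass, then there is a random integral curve $X$ such that $X_t$ has law $u_t\,dx$ for every $t$.} The version on the torus follows from the Euclidean one by embedding $\T^d$ in $\R^{2d}$.

\emph{Step 1: The flow.} Let $X$ be a curve associated with $u\equiv1$. Fix $s$, and let $Y$ be a conditionally independent copy of $X$ given $X_s$. Proposition~\ref{nobranch} gives $X=Y$ a.s., so $X=F^{(s)}(X_s)$ for a Borel map $F^{(s)}$. Put $\Phi=F^{(0)}$. Then $\Phi_t$ preserves measure, and $x\mapsto F^{(t)}(x)_0$ is an a.e.\ inverse of it. If $X'$ is any regular curve, then $\Phi(X'_0)$ is a regular curve that meets $X'$ at time zero. The two therefore coincide, which proves (a).

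\emph{Step 2: The transport equation.} The chain rule shows that $u_0\circ\Phi_t^{-1}$ is a solution. Conversely, let $u$ be a bounded solution and let $c>\|u\|_\infty$. Apply the superposition principle to $c+u$, normalized to unit mass. By (a), the measure $(c+u_t)\,dx$ is the image of $(c+u_0)\,dx$ under $\Phi_t$. This proves (b).

\emph{Step 3: Stability.} In the setting of (c), the equation shows that the $u_n$ are equicontinuous in time for the weak-$*$ topology. Every limit point solves \eqref{TE}. By (b), $u_n(t)\rightharpoonup u_t$ for all $t$. Since $\|u_t\|_{L^2}=\|u_0\|_{L^2}$, the energy inequality forces both strong convergence and the vanishing of the dissipation. \qed

\section{Well-posedness for random drifts}\label{sec prob}

We return to the probability space $(\Omega,\mathcal A,P)$ and assume Condition~\ref{LZ}.

\subsection{Preparation}

The flow $\Phi^j_{s,t}$ is a limit of Euler schemes built from time integrals of $b^j$ over subintervals. By Condition~\ref{LZ}(i), the map $\Phi^j_{0,t}$ is $\F_t$-measurable and the map $\Phi^j_{T,t}$ is $\F^t$-measurable.

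For a path $A$ in $\R^d$, in discrete or continuous time, let $K_\delta(A)$ be the largest number of pairs $s_1<t_1\le s_2<t_2\le\dots$ with $|A_{t_i}-A_{s_i}|>\delta$. This number is unchanged by time reversal, and
\[
K_{2\delta}(A+A')\le K_\delta(A)+K_\delta(A').
\]
If $(U_k)_{k\le N}$ is a square integrable martingale with $U_0=0$, then
\begin{equation}\label{jumps}
EK_\delta(U)\le4\delta^{-2}E|U_N|^2 .
\end{equation}
This is the simplest case of the jump inequality associated with L\'epingle's theorem~\cite{Le}. To prove it, let $\tau_0=0$ and let $\tau_{i+1}$ be the first time after $\tau_i$ with $|U-U_{\tau_i}|>\delta/2$. Each interval $(s_i,t_i]$ contains one of these stopping times, and the increments of $U$ between them are orthogonal.

\subsection{The estimate along smooth flows}

\begin{proposition}\label{expect}
Let $f$ be a random field, a.s.\ in $L^1$, which has a decomposition \eqref{decomp} with terms $a,M,\hat M$ as in Condition~\ref{LZ}. Let $\sigma>0$ satisfy
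\[
E\|\nabla a\|_{L^1([0,T]\times\T^d)}+\big(E\|\nabla M_T\|_{L^2}^2+E\|\nabla\hat M_0\|_{L^2}^2\big)^{1/2}\le\sigma .
\]
Then, for every $j$, the quantity $[f]_j$ is a.s.\ bounded by a random variable with expectation at most $C\sigma$. The constant $C$ depends only on $d$.
\end{proposition}

\begin{proof}
Write $r=r_j$ and $z=(x,y)\in\T^{2d}$. Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ for $|x-y|\le5r$ and to $0$ for $|x-y|\ge6r$. For a field $h$ on $\T^d$ define
\[
Dh(z)=r^{-1}\chi(z)\big(h^{j+1}(y)-h^j(x)\big).
\]
For $|\xi|\le6r$ we have $\|h^{j+1}(\cdot+\xi)-h^j\|_{L^p}\le8r\|\nabla h\|_{L^p}$. Therefore
\begin{equation}\label{D}
\|Dh\|_{L^p(\T^{2d})}^p\le Cr^d\|\nabla h\|_{L^p}^p\quad(p=1,2),\qquad\|Dh\|_{W^{1,\infty}}\le C_j\|h\|_{L^1}.
\end{equation}
The flow $\Psi_{s,t}(z)=(\Phi^j_{s,t}(x),\Phi^{j+1}_{s,t}(y))$ preserves Lebesgue measure. We study the process
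\[
A_t(z)=\int_0^tD(f_u-a_u)(\Psi_{0,u}z)\,du .
\]

\emph{Step 1: Two discrete martingales.} Let $t_i=iT/N$, $\Delta_i=M_{t_{i+1}}-M_{t_i}$ and $\hat\Delta_i=\hat M_{t_i}-\hat M_{t_{i+1}}$. We label trajectories by their initial point in the forward sum and by their final point in the backward sum:
\[
U_k(z)=\sum_{i<k}D\Delta_i(\Psi_{0,t_i}z),\qquad\hat U_k(z)=\sum_{k\le i<N}D\hat\Delta_i(\Psi_{T,t_{i+1}}z).
\]
For fixed $z$, the sequence $U(z)$ is an $(\F_{t_k})$-martingale and $\hat U(z)$ is a backward $(\F^{t_k})$-martingale. By orthogonality of increments, invariance of the measure and \eqref{D},
\[
E\int\big(|U_N|^2+|\hat U_0|^2\big)\,dz=\sum_iE\big(\|D\Delta_i\|_{L^2}^2+\|D\hat\Delta_i\|_{L^2}^2\big)\le Cr^d\sigma^2 .
\]
Set
\[
A^N_k(z)=U_k(z)+(\hat U_0-\hat U_k)(\Psi_{0,T}z)=\sum_{i<k}\big(D\Delta_i(\Psi_{0,t_i}z)+D\hat\Delta_i(\Psi_{0,t_{i+1}}z)\big).
\]
For each realization, $\Psi_{0,T}$ preserves measure. So $\int K_\delta(A^N)\,dz\le\int(K_{\delta/2}(U)+K_{\delta/2}(\hat U))\,dz$, and \eqref{jumps} gives
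\[
E\int K_\delta(A^N(z))\,dz\le Cr^d\sigma^2\delta^{-2}.
\]

\emph{Step 2: Passage to the limit.} Let $\eps_i=\int_{t_i}^{t_{i+1}}\|b_u\|_{L^1}\,du$. During $[t_i,t_{i+1}]$ the flow $\Psi$ moves each point by at most $C_j\eps_i$. By \eqref{decomp}, $\Delta_i+\hat\Delta_i=\int_{t_i}^{t_{i+1}}(f_u-a_u)\,du$. The Lipschitz bound in \eqref{D} then yields
\[
\sup_{k,z}|A^N_k(z)-A_{t_k}(z)|\le C_j\|f-a\|_{L^1}\max_i\eps_i+C_j\Big(\sum_i\eps_i^2\Big)^{1/2}\Big(\sum_i\|\hat\Delta_i\|^2_{L^2}\Big)^{1/2}.
\]
As $N\to\infty$, both $\max_i\eps_i$ and $\sum_i\eps_i^2$ tend to zero a.s., while $E\sum_i\|\hat\Delta_i\|_{L^2}^2=E\|\hat M_0\|_{L^2}^2$. The error thus tends to zero in probability, and a.s.\ along a subsequence. The path $A(z)$ is continuous and the inequality in the definition of $K_\delta$ is strict. Hence $K_\delta(A(z))\le\liminf K_\delta(A^N(z))$ along this subsequence. By Fatou's lemma,
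\begin{equation}\label{osc}
E\int K_\delta(A(z))\,dz\le Cr^d\sigma^2\delta^{-2}.
\end{equation}

\emph{Step 3: Construction of a control.} For each $z$, let $\tau_0=0$ and let $\tau_{i+1}$ be the first time after $\tau_i$ with $|A-A_{\tau_i}|=2\delta$. Let $\tilde A(z)$ interpolate $A(z)$ linearly between these times and stay constant after the last one. Then $|A-\tilde A|\le4\delta$, and the total variation of $\tilde A$ is at most $2\delta K_\delta(A)$. Define $g_\delta$ by
\[
g_\delta(t,\Psi_{0,t}z)=|\partial_t\tilde A_t(z)|+|Da_t(\Psi_{0,t}z)| .
\]
Every pair of trajectories in Definition~\ref{def control} has the form $\Psi_{0,\cdot}z$, and $\chi=1$ along it on $[s,t]$. So $(8\delta,g_\delta)$ controls $f$ at level $j$. By \eqref{osc} and \eqref{D},
\[
r^{-d}E\|g_\delta\|_{L^1}\le C(\sigma^2\delta^{-1}+\sigma).
\]
For $2^k\le m<2^{k+1}$ we use this control with $\delta_k=\sigma2^{-k/2}$. It follows that
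\[
[f]_j\le\sum_{k\ge0}2^{-2k/3}\big(16\,\delta_k2^k+r^{-d}\|g_{\delta_k}\|_{L^1}\big).
\]
The right-hand side has expectation at most $C\sigma\sum_k2^{-k/6}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $\sigma$ be a bound as in Proposition~\ref{expect} for $b$. The field $b-b^\ell$ has the decomposition \eqref{decomp} with terms $a-a^\ell$, $M-M^\ell$ and $\hat M-\hat M^\ell$. By dominated convergence it admits bounds $\sigma_\ell\to0$.

Replace each $[\,\cdot\,]_j$ in $\Gamma_n$ by its majorant from Proposition~\ref{expect}, and call the result $\bar\Gamma_n$. Then $E\bar\Gamma_n(b)\le C\sigma$ and $E\bar\Gamma_n(b-b^\ell)\le C\sigma_\ell$ for all $n$. Fatou's lemma and H\"older's inequality give
\[
E\Big[\liminf_{n\to\infty}\bar\Gamma_n(b-b^\ell)^{1/3}\big(1+\bar\Gamma_n(b)\big)^{2/3}\Big]\le C\sigma_\ell^{1/3}(1+\sigma)^{2/3}.
\]
The right-hand side tends to zero as $\ell\to\infty$. The hypotheses of Theorem~\ref{criterion} therefore hold almost surely. \qed

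\section{Markov drifts}

Let $\eta$ be a stationary Markov process with one-time law $\mu$. Here and in Theorem~\ref{GK thm}, Markov processes are jointly measurable and their semigroup is strongly continuous on $L^2(\mu)$. Let $\LL$ be the generator. We assume that
\[
S=\tfrac12(\LL+\LL^*)
\]
is essentially self-adjoint on $\mathcal D=D(\LL)\cap D(\LL^*)$. This is automatic if $\eta$ is reversible. Denote the closure again by $S$, and put $\|h\|_{-1}^2=\langle h,(1-S)^{-1}h\rangle_{L^2(\mu)}$.

\begin{theorem}\label{markov}
Let $v=v(t,x,\eta)$ belong to $L^2(dt\,dx\,d\mu)$ and be divergence-free in $x$. Suppose that its Fourier coefficients in $x$ satisfy
\begin{equation}\label{KV}
\int_0^T\sum_k|k|^2\,\|\hat v_k(t,\cdot)\|_{-1}^2\,dt<\infty .
\end{equation}
Then $b(t,x)=v(t,x,\eta_t)$ satisfies Condition~\ref{LZ}. In particular it is almost surely well-posed.
\end{theorem}

\begin{proof}
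Let $\F_t$ and $\F^t$ be the completed $\sigma$-fields generated by $\eta$ on $[0,t]$ and on $[t,T]$. Then (i) holds. For (ii) we use the classical forward--backward construction~\cite{LZ,KLO}. For real $\phi\in\mathcal D$, the expressions
\[
\frac12\Big(\phi(\eta_t)-\phi(\eta_s)-\int_s^t\LL\phi(\eta_u)\,du\Big),\qquad
\frac12\Big(\phi(\eta_s)-\phi(\eta_t)-\int_s^t\LL^*\phi(\eta_u)\,du\Big)
\]
are the increments of a forward and of a backward martingale. Each has variance $\frac12(t-s)\langle\phi,-S\phi\rangle$. Their sum is $-\int_s^tS\phi(\eta_u)\,du$.

Now let $t\mapsto\phi_t$ be a step function with values in $\mathcal D$, and let $h_t=(1-S)\phi_t$. Concatenating the increments above, we get martingales $M^h$, $\hat M^h$ and a process $a^h_t=\phi_t(\eta_t)$ such that
\begin{gather*}
\int_s^t\big(h_u(\eta_u)-a^h_u\big)\,du=(M^h_t-M^h_s)+(\hat M^h_s-\hat M^h_t),\\
E\int_0^T|a^h_t|^2\,dt+E|M^h_T|^2+E|\hat M^h_0|^2=\int_0^T\langle\phi_t,(1-S)\phi_t\rangle\,dt=\int_0^T\|h_t\|_{-1}^2\,dt .
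\end{gather*}
By essential self-adjointness, such $h$ are dense in $L^2(dt\,d\mu)$. The map $h\mapsto(a^h,M^h,\hat M^h)$ is linear and $\|\cdot\|_{-1}\le\|\cdot\|_{L^2(\mu)}$. So both identities extend to every real or complex $h\in L^2(dt\,d\mu)$.

Apply this to the components of each $\hat v_k$, multiply by $e^{ik\cdot x}$ and sum over $k$. By \eqref{KV}, the series for $M_t$ and $\hat M_t$ converge in $L^2(\Omega;H^1)$, and the series for $a$ converges in $L^2(\Omega\times[0,T];H^1)$. This gives \eqref{decomp}.
\end{proof}

If $\eta$ is reversible, then $(1-S)^{-1}=\int_0^\infty e^{-t}e^{t\LL}\,dt$. For time-independent $v$, condition \eqref{KV} is then \eqref{GK}, and Theorem~\ref{GK thm} follows.

\section{Individual trajectories for Gaussian drifts}

\subsection{Assumptions and statement}

In this section $b$ need not be divergence-free. We take
\[
b(t,x)=\sum_i\eta_i(t)e_i(x),\qquad e_i(x)=c_i\cos(k_i\cdot x+\vartheta_i),
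\]
where $c_i\in\R^d$, $\vartheta_i\in\R$, $k_i\in2\pi\Z^d$ and $|k_i|\to\infty$. The $\eta_i$ are independent centered Gaussian processes with covariance $e^{-\lambda_i|t-s|}$, $\lambda_i>0$.

\begin{theorem}\label{gauss}
Assume that for some $\eps,\Lambda>0$ and all $n\ge1$,
\begin{equation}\label{G}
\sum_{|k_i|>2^n}|c_i|^2\le\Lambda2^{-2\eps n},\qquad G_n:=\sum_{|k_i|\le2^n}\frac{|k_i|^2|c_i|^2}{\lambda_i}\le\Lambda n .
\end{equation}
Then almost surely $b\in L^1_tC_x$, exactly one integral curve passes through each point of $[0,T]\times\T^d$, and these curves form a flow of homeomorphisms $\Phi_{s,t}$. If $\sup_nG_n<\infty$, then $E\|\nabla\Phi_{s,t}\|_{L^m}^m<\infty$ for all $s,t$ and all finite $m$.
\end{theorem}

After diagonalizing $P_k$, the ensemble \eqref{ensemble} has this form, with $\eps=\alpha$ and $G_n\le C\sum_{j\le n}4^{j(1-\alpha-\beta)}$. So Theorem~\ref{critical} is a special case.

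Let $b_n$ be the sum over $|k_i|\le2^n$. In this section $\Phi^n_{s,t}$ denotes the flow of $b_n$, lifted to $\R^d$.

\subsection{A closed system for the moments}

\begin{lemma}\label{moments}
For every even $m$ and all $s,t\in[0,T]$,
\[
E\|\nabla\Phi^n_{s,t}\|_{L^m}^m\le C_{m,d}\,e^{(m+1)^2G_n|t-s|}.
\]
\end{lemma}

\begin{proof}
The field $b_n$ is stationary, and $-b_n(-t)$ has the same law as $b_n(t)$. So we may take $s=0<t$. Let $\varphi_t$ be one component of $\Phi^n_{0,t}$. Let $\xi$ denote the initial value of the finitely many $\eta_i$ that occur in $b_n$, and set
\[
w(t,x,\xi)=E\big[(\nabla\varphi_t(x))^{\otimes m}\,\big|\,\eta(0)=\xi\big].
\]
We have $\eta_i(t)=e^{-\lambda_it}\xi_i+\zeta_i(t)$, with $\zeta$ Gaussian and independent of $\xi$. By Gronwall's lemma, each derivative of $\nabla\varphi_t$ in $(x,\xi)$ is bounded by $C\exp(C|\xi|+C\sup|\zeta|)$, with $C$ depending on $n$. Hence $w$ is smooth in $(x,\xi)$, with derivatives bounded by $Ce^{C|\xi|}$. This justifies the computations below.

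The backward Kolmogorov equation for the diffusion $(\Phi^n,\nabla\Phi^n,\eta)$ gives the closed system
\[
\partial_tw=\sum_i\lambda_i(\partial_{\xi_i}^2-\xi_i\partial_{\xi_i})w+\sum_i\xi_i\,(e_i\cdot\nabla_xw+B_iw).
\]
Here $B_i(x)$ is the sum of the actions of $(\nabla e_i)^{\mathsf T}$ on the $m$ tensor indices. The symmetric matrix $H_i=\frac12(B_i+B_i^{\mathsf T}-\diverg e_i)$ does not depend on $\xi$, and its operator norm is at most $(m+1)|k_i||c_i|$.

Take the scalar product with $w$ in $L^2$ of Lebesgue measure in $x$ and standard Gaussian measure in $\xi$. Integrate by parts, first in $x$ and then in $\xi_i$:
\begin{align*}
\frac12\frac d{dt}\|w\|^2+\sum_i\lambda_i\|\partial_{\xi_i}w\|^2
&=\sum_i\langle\xi_iw,H_iw\rangle=2\sum_i\langle\partial_{\xi_i}w,H_iw\rangle\\
&\le\sum_i\lambda_i\|\partial_{\xi_i}w\|^2+(m+1)^2G_n\|w\|^2 .
\end{align*}
Since $\|w(0)\|=1$, we get $\|w(t)\|\le e^{(m+1)^2G_nt}$. The integral of the component $(p,\dots,p)$ of $w(t)$ is $E\int(\partial_p\varphi_t)^m\,dx$, and it is at most $\|w(t)\|$.
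\end{proof}

\subsection{Proof of Theorem~\ref{gauss}}

We write $\|\cdot\|_m$ for the norm of $L^m(\Omega\times\T^d)$. For $m>d$ we use the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|F\|_\infty\le C_m\|F\|_{L^m}^{1-d/m}\|F\|_{W^{1,m}}^{d/m}.
\end{equation}

\emph{Step 1: Approximation of the drift.} By Gaussianity and \eqref{G}, the field $(b_{n+1}-b_n)(t)$ has $\|\cdot\|_m$-norm at most $C_m2^{-\eps n}$. Its gradient has norm at most $C_m2^{n-\eps n}$. Apply \eqref{GN} with $m$ large and sum over the levels to get
\begin{equation}\label{tail}
\big(E\|b(t)-b_n(t)\|_\infty^2\big)^{1/2}\le C2^{-\eps n/2}.
\end{equation}
In particular, almost surely, $b\in L^1_tC_x$ and $b_n\to b$ in this space. Integral curves through every point exist by Carath\'eodory's theorem.

\emph{Step 2: Lipschitz bounds for short times.} Let $|t-s|\le h\le1$. Below, $C_m$ is independent of $n$ and $h$. Lemma~\ref{moments} and \eqref{G} give $\|\nabla\Phi^n_{s,t}\|_m\le C_me^{C_mnh}$ for every finite $m$. Variation of constants gives
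\[
\nabla^2\Phi^n_{s,t}=\int_s^t\big(\nabla\Phi^n_{u,t}\,\nabla^2b_n(u)\big)\circ\Phi^n_{s,u}\,\big[\nabla\Phi^n_{s,u},\nabla\Phi^n_{s,u}\big]\,du .
\]
We have $\|\nabla^2b_n(u)\|_m\le C_m4^n$. For any random field $F$, a change of variables shows that $\|F\circ\Phi^n_{s,u}\|_m^m\le\|F\|_{2m}^m\|\det\nabla\Phi^n_{u,s}\|_2$. H\"older's inequality therefore yields $\|\nabla^2\Phi^n_{s,t}\|_m\le C_m4^ne^{C_mnh}$. By \eqref{GN},
\[
\big(E\|\nabla\Phi^n_{s,t}\|_\infty^m\big)^{1/m}\le C_m4^{nd/m}e^{C_mnh}.
\]
Choose first $m$ large and then $h$ small. We obtain
\begin{equation}\label{lip}
\big(E\|\nabla\Phi^n_{s,t}\|_\infty^2\big)^{1/2}\le C2^{\eps n/4}\qquad\text{for }|t-s|\le h .
\end{equation}

\emph{Step 3: Duality.} For rational $q\in[0,T]$ put
\[
R_n(q)=\int_{[0,T]\cap[q-h,q+h]}\|\nabla\Phi^n_{t,q}\|_\infty\,\|b(t)-b_n(t)\|_\infty\,dt .
\]
By \eqref{tail} and \eqref{lip}, $ER_n(q)\le C2^{-\eps n/4}$. So almost surely $R_n(q)\to0$ for all rational $q$. Fix such a realization.

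The function $(t,x)\mapsto\Phi^n_{t,q}(x)$ is $C^1$ and is annihilated by $\partial_t+b_n\cdot\nabla$. Along any integral curve $X$ of $b$ we thus have
\[
\frac d{dt}\Phi^n_{t,q}(X_t)=\nabla\Phi^n_{t,q}(X_t)\,(b-b_n)(t,X_t).
\]
It follows that $|X_q-\Phi^n_{s,q}(X_s)|\le R_n(q)$ whenever $|s-q|\le h$. Two integral curves that meet at time $s$ therefore agree at all rational times within distance $h$ of $s$. By continuity and iteration they agree on $[0,T]$.

Uniqueness and the Arzel\`a--Ascoli theorem imply that $\Phi_{s,t}(x)$ is jointly continuous and that $\Phi^n\to\Phi$ uniformly. The inverse of $\Phi_{s,t}$ is $\Phi_{t,s}$. The last assertion of the theorem follows from Lemma~\ref{moments}, lower semicontinuity of the Sobolev norm and Fatou's lemma. \qed

\section{Examples and a counterexample}\label{sec ex}

\subsection{Well-posed drifts}

\begin{example}[Intermittent fields]
Let $v_1,v_2,\dots$ be independent, centered, divergence-free random fields with arbitrary laws. Resample each $v_j$ at the times of its own Poisson process of rate $\lambda_j$, and let $b$ be the sum. This drift is reversible, and the covariance in \eqref{GK} is $\sum_je^{-\lambda_jt}E|\hat v_{j,k}|^2$. By Theorem~\ref{GK thm}, $b$ is almost surely well-posed if
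\[
\sum_j\Big(E\|v_j\|_{L^2}^2+\frac{E\|\nabla v_j\|_{L^2}^2}{1+\lambda_j}\Big)<\infty .
\]
For instance, take any divergence-free $v\in L^2$ and resample the sign of its modes $\pm k$ at rate $|k|^2$. The result is well-posed. At each time it has the same Fourier amplitudes as $v$, so it need not lie in any $H^s$ with $s>0$.
\end{example}

\begin{example}[L\'evy noise]
Let $W$ be any L\'evy process in $\R^d$, with $Ee^{ik\cdot W_t}=e^{-t\psi(k)}$. Let $v\in L^2([0,T]\times\T^d)$ be deterministic and divergence-free, with
\[
\int_0^T\sum_k\frac{|k|^2}{1+\operatorname{Re}\psi(k)}\,|\hat v_k(t)|^2\,dt<\infty .
\]
Then $v(t,x+W_t)$ is almost surely well-posed. To see this, let $\eta_t=\eta_0+W_t$ with $\eta_0$ uniform on $\T^d$. The characters $e^{ik\cdot\eta}$ form an eigenbasis of $S$, with eigenvalues $-\operatorname{Re}\psi(k)$. So Theorem~\ref{markov} applies to $v(t,x+\eta_t)$. Well-posedness is invariant under translations, and $\eta_0$ can be removed.

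Thus $dX=v(t,X)\,dt+dW$ has, path by path, a unique regular Lagrangian flow. For a nondegenerate stable process of index $\gamma\in(0,2]$, the condition is $v\in L^2_tH^{1-\gamma/2}_x$, in every dimension. Here all scales of the drift are driven by the same finite-dimensional process.
\end{example}

\subsection{A counterexample}

\begin{example}
Fix $\alpha\in(1/2,1)$. By~\cite{CCS}, there is a divergence-free $v_0\in C^\alpha([0,T]\times\T^2)$ for which \eqref{TE} has two bounded solutions with the same datum. This field lies in $L^2_tH^s_x$ for all $s<\alpha$. Taking $\eta$ constant and $\alpha$ close to $1$, we see that $|k|^2$ in \eqref{KV} cannot be replaced by a smaller power.

Nor can $S$ be replaced by the full generator $\LL$. Let $p$ be a standard Gaussian vector, let $y_0$ be uniform on $\T^2$ and independent of $p$, and put $\eta_t=(y_0+tp,p)$. Consider
\[
b(t,x)=v(t,x,\eta_t)=p+v_0(t,x-y_0-tp).
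\]
This is a Galilean transform of $v_0$, so every realization is ill-posed. However, for $k\ne0$,
\[
\operatorname{Re}\langle\hat v_k,(1-\LL)^{-1}\hat v_k\rangle=|\hat v_{0,k}(t)|^2\,E\frac1{1+(k\cdot p)^2}\le\frac{C}{|k|}\,|\hat v_{0,k}(t)|^2 .
\]
Since $v_0\in L^2_tH^{1/2}_x$, the analogue of \eqref{KV} with $\LL$ holds. The decorrelation of this drift comes entirely from its being swept along with the particles, and it does not restore uniqueness. The norm in \eqref{KV} ignores such decorrelation, because here $S=0$.
\end{example}

\end{document}
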